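\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Boundary uniqueness for quasiregular mappings]{The uniqueness theorem of F.~and M.~Riesz fails for quasiregular mappings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded quasiregular mappings of the unit ball of $\R^n$, $n\geq 3$, are shown not to obey the
boundary uniqueness theorem of F.~and M.~Riesz. There is a locally injective quasiregular mapping
which is Lipschitz in the closed ball and vanishes on a boundary set of nearly full measure.
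Without continuity up to the boundary, the angular limit can be zero outside a set of Hausdorff
dimension at most $n-2+\varepsilon$. In fact, every bounded measurable mapping of the sphere into $\R^n$
is almost everywhere the boundary function of a bounded locally injective $K(n)$-quasiregular mapping.
\end{abstract}

\maketitle

\section{Introduction}

Let $\B$ be the open unit ball of $\R^n$. A continuous mapping $f$ of a domain of $\R^n$ into $\R^n$
is $K$-quasiregular if it belongs to $W^{1,n}_{\rm loc}$ and
\begin{equation*}
  \nm{Df}^n \leq K \det Df \quad \text{almost everywhere},
\end{equation*}
where $\nm{\cdot}$ is the operator norm. Much of geometric function theory extends to these mappings;
see the monographs \cite{R:1993,V:1988}. Their boundary behavior, whose study was begun by
Martio and Rickman \cite{MR:1972}, is less well understood.

The theorem of F.~and M.~Riesz states that a bounded analytic function in the unit disc vanishes
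identically if its radial limit is zero on a set of positive length. The counterpart in space is
one of the basic questions of the boundary theory:
\begin{enumerate}
\item[\rm (Q)] Let $n\geq 3$, and let $f$ be bounded and quasiregular in $\B$. If $f$ has radial
limit zero on a set of positive surface measure, must $f$ be constant?
\end{enumerate}
For $n=2$ the answer is negative, because a quasiconformal self-map of the disc may have
singular boundary values \cite{BA:1956}. This argument is not available for $n\geq 3$, where the boundary
values are themselves quasiconformal and preserve null sets. Uniqueness does hold for injective
mappings, by a modulus estimate. It also holds under conditions which restrict how often values near zero
are taken, see Koskela \cite{K:1995} and Miklyukov and Vuorinen \cite{MV:1998}.
The closest examples known to us concern the existence of limits: Heinonen and Rickman \cite{HR:2002}
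found bounded quasiregular mappings for $n=3$ without radial limits on sets of dimension arbitrarily close
to two. Radial limits of locally injective mappings are studied in \cite{Ra:2008}.
To our knowledge, (Q) has remained open even for mappings which are continuous in~$\overline{\B}$.

We answer (Q) in the negative in every dimension $n\geq 3$. Neither local injectivity nor Lipschitz
continuity restores uniqueness, and the boundary function of a bounded quasiregular mapping turns out
to be subject to no restriction at all, up to null sets.

\section{Results}

Throughout, $n\geq 3$. Locally injective mappings are, in particular, non-constant.

\subsection{Zero sets of Lipschitz mappings}

The following result settles (Q).

\begin{theorem} \label{thm:lip}
For every $m\geq 1$ there is $K=K(n,m)$ with the following property. For each $\varepsilon>0$ there exist
a compact set $E\subset\partial\B$ of normalized surface measure greater than $1-\varepsilon$, a constant $C$, and
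a locally injective $K$-quasiregular Lipschitz mapping $f\colon\B\to\B\setminus\{0\}$ such that
\begin{equation*}
  |f(y)| \leq C \dist(y,E)^m, \quad y\in\B.
\end{equation*}
In particular, the continuous extension of $f$ to $\overline{\B}$ vanishes on $E$.
\end{theorem}

The uniqueness theorems in \cite{K:1995,MV:1998} assume a finite Dirichlet integral, together with a decay rate for
its part over the set $\{|f|<\delta\}$ as $\delta\to 0^+$. By Theorem~\ref{thm:lip}, quasiregularity is
no substitute for the second assumption.

\begin{remark}
The constant $K$ cannot be taken close to one, since non-constant quasiregular mappings of $\B$
with sufficiently small dilatation are injective \cite{MS:1979}. \hfill $\diamond$
\end{remark}

\subsection{Constant angular limits}

If continuity up to the boundary is not required, then the limit can be zero almost everywhere, and
more is true. Let $\mathcal{H}^\alpha$ denote the $\alpha$-dimensional Hausdorff measure.

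\begin{theorem} \label{thm:ae}
Let $n-2<\alpha\leq n-1$. There exists a locally injective quasiregular mapping
$f\colon\B\to\B\setminus\{0\}$ which has angular limit zero at $\mathcal{H}^\alpha$-almost every point of~$\partial\B$.
\end{theorem}

Theorem~\ref{thm:ae} may be compared with Tukia's strongly singular quasisymmetric mappings of the line \cite{T:1989}.
We make no claim that the bound $n-2$ is optimal.

\subsection{Prescribed boundary values}

The constant function can be replaced by any other.

\begin{theorem} \label{thm:lusin}
There is $K=K(n)$ such that, for every measurable $\varphi\colon\partial\B\to\overline{\B}$, some
locally injective $K$-quasiregular mapping $f\colon\B\to\B$ has angular limit $\varphi(\zeta)$ at almost every $\zeta\in\partial\B$.
\end{theorem}

All three theorems come from one piecewise affine construction. We attach a tall tent to the image of a boundary cube,
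divide the faces of the tent into Whitney cubes, and repeat. The tents are allowed to overlap, so they can grow while the cubes
shrink. Each generation of cubes is rotated so that the new tents stretch the direction which has been stretched least,
and this keeps the dilatation bounded. Iterating bumps over Whitney cubes is an idea of Wolff \cite{W:1995}, and enlarging an induced
metric by rank-one steps goes back to Nash \cite{N:1954}. Injective snowflake constructions of quasiconformal
mappings appear in \cite{B:1999,DT:1999}.

\section{Proof of Theorem~\ref{thm:lip}} \label{sec:constr}

Let $d=n-1$, write points of $\R^n$ as $z=(x,t)\in\R^d\times\R$, and let $e=(0,1)$. We work in
$\HH=\R^d\times(0,\infty)$ and identify $\partial\HH$ with $\R^d$. The construction depends on a parameter $\Lambda\geq 1$, which is
fixed in Lemma~\ref{lemma:small}. Put
\begin{equation*}
  \kappa = \big( \sqrt{d}\, (7\Lambda)^d \big)^d, \quad K=\kappa\, (63\Lambda)^n.
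\end{equation*}

For a linear map $T$ between Euclidean spaces, let $J(T)$ be the factor by which it multiplies volumes of its
domain. A linear map $L\colon\R^n\to\R^n$, with restriction $T=L|_{\R^d}$, is called \emph{admissible} if
\begin{equation} \label{eq:adm}
  \nm{T}^d < \kappa\, J(T) \quad\text{and}\quad \nm{L}^n < \kappa\, (21\Lambda)^n \det L.
\end{equation}
This is an open condition. It holds for the identity, and it is preserved when $L$ is followed by a sense-preserving similarity.

A \emph{cell} is a pair $(Q,A)$. Here $Q\subset\R^d$ is a closed cube of any orientation, with center $c$ and side length $2r$,
and $A$ is an affine map of $\R^n$ with admissible linear part $L$, such that
\begin{enumerate}
\item[\rm (C1)] the minimum of $|T\xi|$ over unit vectors $\xi\in\R^d$ is attained in the direction of a main diagonal of $Q$;
\item[\rm (C2)] $A(x,0)\cdot e\geq 2r\nm{T}$ for all $x\in Q$.
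\end{enumerate}
We often denote a cell by $Q$ alone, and attach the subscript $Q$ to the associated objects.

Let $\nu$ be the unit normal of $T\R^d$ for which $\nu\cdot Le<0$. The cell is \emph{good} if the angle
between $\nu$ and $-e$ is at least $\pi/8$, and \emph{bad} otherwise. Define
\begin{equation*}
  w = \Lambda\nm{T}\, \frac{\nu+e}{1+\nu\cdot e} \ \text{ for good cells}, \qquad
  w = \nm{T}\,\nu \ \text{ for bad cells}.
\end{equation*}
For a good cell, $w\cdot\nu=w\cdot e=\Lambda\nm{T}$ and $1+\nu\cdot e\geq 1-\cos(\pi/8)>1/16$. Since
$|\nu+e|^2=2(1+\nu\cdot e)$, in both cases
\begin{equation} \label{eq:w}
  w\cdot\nu\geq\nm{T}, \quad |w|\leq 6\Lambda\nm{T}.
\end{equation}

Let $u$ run through the $2d$ outer unit normals of the faces of $Q$, and put
\begin{equation*}
  \sigma(x,t) = \max_u \, (x-c)\cdot u + 2t - r.
\end{equation*}
The sets $P=\{(x,t)\in\overline{\HH} : \sigma\leq t\}$ and $P^*=\{(x,t)\in\overline{\HH} : \sigma\leq 0\}$ are pyramids
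with base $Q$ and heights $r$ and $r/2$. The \emph{tent map} of the cell is defined in $\overline{\HH}$ by
\begin{equation*}
  G(x,t) =
  \begin{cases}
    A(x,t), & \sigma\geq t,\\
    A(x,\sigma), & 0\leq\sigma\leq t,\\
    A(x,0)-\sigma w, & \sigma\leq 0,
  \end{cases}
  \qquad \sigma=\sigma(x,t).
\end{equation*}
It is continuous and injective. Indeed, it is the homeomorphism $(x,t)\mapsto(x,\min\{t,\sigma\})$ followed by
the map which equals $A(x,t)$ for $t\geq 0$ and $A(x,0)-tw$ for $t\leq 0$. The latter is a homeomorphism, as $Le$ and $w$
point to opposite sides of~$T\R^d$.

Let $\Sigma_u$ be the set of interior points of $Q$ at which the maximum defining $\sigma$ is attained only by $u$.
These open convex sets cover $Q$ apart from finitely many hyperplanes. Over $\Sigma_u$, the derivative of $G$
in $P\setminus P^*$ is $LM_u$, where
\begin{equation*}
  M_u(x,t)=(x,\,x\cdot u+2t), \quad \nm{M_u}\leq 3, \quad \det M_u=2.
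\end{equation*}
In the part of $P^*$ over $\Sigma_u$, the map $G$ agrees with an affine map $A_u$. Its linear part $L_u$ and the restriction $T_u=L_u|_{\R^d}$ are
\begin{equation*}
  L_u(x,t)=Tx-(x\cdot u+2t)\,w, \quad T_u x=Tx-(x\cdot u)\,w.
\end{equation*}

For each $u$, take a dyadic grid in $\R^d$ with side lengths $2^{-j}r$, $j\in\Z$, rotated so that its cubes satisfy (C1) for $T_u$.
Consider the maximal cubes $Q'\subset\Sigma_u$ of this grid such that $\dist(Q',\partial\Sigma_u)\geq 14r'$, where $2r'$
is the side length of $Q'$. They cover $\Sigma_u$ and have disjoint interiors. The pairs $(Q',A_u)$ are the \emph{children} of $(Q,A)$.

\begin{lemma} \label{lemma:cell}
Every child $(Q',A_u)$ of a cell $(Q,A)$ is a cell. Moreover:
\begin{enumerate}
\item[\rm (i)] $\sigma(x,0)\leq -14r'$ on $Q'$. Hence $r'\leq r/14$, and $\sigma<0$ on $P_{Q'}$.
\item[\rm (ii)] $G\cdot e\geq r\nm{T}$ on $P^*$, and $\nm{L_u}\leq 21\Lambda\nm{T}$.
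\item[\rm (iii)] If $Q$ is good, then $\nm{T_u}\geq\Lambda\nm{T}$. If $Q$ is bad, then $\nm{T_u}\geq\nm{T}$ and $Q'$ is good.
\item[\rm (iv)] If $\beta>d-1$, then the sum of $(r')^\beta$ over all children is at most $C_\beta\, r^\beta$,
where $C_\beta$ depends only on $\beta$ and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $L_u$ is admissible. It is the map $M_u$ followed by $(x,t)\mapsto Tx-tw$, and the determinant of the latter
is $J(T)\,w\cdot\nu$. By \eqref{eq:adm} and \eqref{eq:w},
\begin{equation*}
  \nm{T_u}\leq 7\Lambda\nm{T}, \quad \nm{L_u}\leq 21\Lambda\nm{T}, \quad \det L_u\geq 2J(T)\nm{T}>\nm{T}^n/\kappa.
\end{equation*}
This gives the second inequality of \eqref{eq:adm} for $L_u$. To prove the first one, let $V$ be the orthogonal complement of $u$ in $\R^d$.
Since $T_u=T$ on $V$,
\begin{equation*}
  J(T)=J(T|_V)\dist(Tu,TV), \quad J(T_u)=J(T|_V)\dist(Tu-w,TV).
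\end{equation*}
Here $\dist(Tu-w,TV)\geq w\cdot\nu\geq\nm{T}$. The unit vector $\xi$ in (C1) satisfies $|\xi\cdot u|=1/\sqrt{d}$ and
$|T\xi|\leq J(T)^{1/d}$. As $T\xi-(\xi\cdot u)Tu\in TV$, it follows that $\dist(Tu,TV)\leq\sqrt{d}\,J(T)^{1/d}$. Therefore
$J(T_u)\geq J(T)^{1-1/d}\nm{T}/\sqrt{d}$, and
\begin{equation*}
  \frac{\nm{T_u}^d}{J(T_u)} \leq \sqrt{d}\,(7\Lambda)^d \left( \frac{\nm{T}^d}{J(T)} \right)^{1-1/d}
  < \kappa^{1/d}\,\kappa^{1-1/d}=\kappa.
\end{equation*}

(i) For $x\in\Sigma_u$, the number $-\sigma(x,0)$ is the distance from $x$ to $\partial Q$. It is at most $r$ and at least
$\dist(x,\partial\Sigma_u)$. The last claim follows as $t\leq r'$ on $P_{Q'}$.

(ii) The bound for $\nm{L_u}$ was obtained above. On $P^*$ we have $G\cdot e=A(x,0)\cdot e+|\sigma|\,w\cdot e$,
where $|\sigma|\leq r$ and $w\cdot e\geq-\nm{T}$. Now use (C2).

We can now verify (C2) for the child; (C1) holds by construction. Let $x\in Q'$. If $Q$ is good, then (i) gives
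$A_u(x,0)\cdot e\geq 14r'\Lambda\nm{T}\geq 2r'\nm{T_u}$. If $Q$ is bad, then $\nm{T_u}\leq 2\nm{T}$, and
$A_u(x,0)\cdot e\geq r\nm{T}\geq 2r'\nm{T_u}$ by (i) and (ii).

(iii) Both estimates follow from $\nm{T_u}\geq|T_uu\cdot\nu|=w\cdot\nu$. Suppose that $Q$ is bad, and let $\gamma$ be the angle between $\nu$
and the normal $\nu'$ of the child. Since $\nu'$ is orthogonal to $Tu-w$, and $Tu$ is orthogonal to $\nu$,
\begin{equation*}
  \nm{T}\cos\gamma=\nu'\cdot w=\nu'\cdot Tu\leq\nm{T}\sin\gamma.
\end{equation*}
Thus $\gamma\geq\pi/4$, and the angle between $\nu'$ and $-e$ exceeds $\pi/8$.

(iv) By maximality, $Q'$ is contained in the $(28+4\sqrt{d})r'$-neighborhood of $\partial\Sigma_u$, and $\partial\Sigma_u$ lies in
the union of $2d$ hyperplanes. Comparing volumes, we see that there are at most $C(n)\,2^{j(d-1)}$ children with $r'=2^{-j}r$.
Summation over $j\geq 0$ completes the proof.
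\end{proof}

Fix a cell $(Q_0,A_0)$, the \emph{root}, and write $r_0,T_0$ for its data. Its descendants form generations $k=0,1,2,\dotsc$, the root being generation zero.
Cubes of the same generation have disjoint interiors, so their pyramids $P_Q$ do not meet in $\HH$.
By Lemma~\ref{lemma:cell}(i), only finitely many descendants have $r_Q$ above a given positive number. Hence the collection of all
the pyramids is locally finite in $\HH$.

A \emph{tree} is a family $\F$ of descendants which contains the root and the parent of each of its other members. Given a tree, define
$g\colon\HH\to\R^n$ by $g(z)=G_Q(z)$, where $Q\in\F$ is the cell of highest generation such that $z\in P_Q$. If there is no
such cell, let $g(z)=A_0(z)$.

\begin{lemma} \label{lemma:tree}
The mapping $g$ is locally injective and $K$-quasiregular. If $Q\in\F$ is the cell of highest generation such that $z\in P_Q^*$, then
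\begin{equation} \label{eq:tree}
  g(z)\cdot e\geq r_Q\nm{T_Q}, \quad \nm{Dg(z)}\leq 63\Lambda\nm{T_Q},
\end{equation}
the latter for almost every such $z$. If there is no such cell, then $g(z)=G_{Q_0}(z)$, and this point either equals $A_0(z)$ or belongs to $A_0(P_{Q_0})$.
\end{lemma}

\begin{proof}
Outside $P_{Q_0}$ there is nothing to prove. Let $z\in\HH$, and let $Q'\in\F$ be the cell of highest generation with $z\in P_{Q'}$.
A small neighborhood of $z$ meets no other pyramid of $\F$ of the same or a higher generation. If $Q'$ has a parent,
then the tent map of the parent equals $A_{Q'}$ near $P_{Q'}$ by Lemma~\ref{lemma:cell}(i). Consequently, $g=G_{Q'}$ near $z$.
Thus $g$ is locally injective and locally piecewise affine. Almost everywhere, its derivative is either admissible or of the form $LM_u$
with $L$ admissible. Hence $g$ is $K$-quasiregular.

If $z\in P^*_{Q'}$, then $Q=Q'$ and \eqref{eq:tree} follows from Lemma~\ref{lemma:cell}(ii). Otherwise $g(z)=A_{Q'}(z')$ for some $z'\in P_{Q'}$,
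and the derivative is of the form $L_{Q'}M_u$. If $Q'$ is the root, this gives the last assertion. If not, then $Q$ is the parent of $Q'$ and
$g(z)=G_Q(z')$ with $z'\in P_Q^*$, so that Lemma~\ref{lemma:cell}(ii) applies again.
\end{proof}

The constant in Lemma~\ref{lemma:cell}(iv) does not depend on $\Lambda$. This allows us to make most of the tents large.

\begin{lemma} \label{lemma:small}
Let $d-1<\alpha\leq d$ and $m\geq 1$. There is $\theta=\theta(n,\alpha)\in(0,1)$ such that the following holds for $\Lambda=\theta^{-2(m+1)}$ and any root.
Call a cell $Q$ of generation $k$ \emph{small} if $r_Q<\theta^kr_0$.
\begin{enumerate}
\item[\rm (i)] The sum of $r_Q^\alpha$ over the small cells of generation $k$ is at most $4^{-k}r_0^\alpha$.
\item[\rm (ii)] All other cells of generation $k$ satisfy $r_Q\nm{T_Q}\geq\Lambda^{-1/2}\,\theta^{-km}\,r_0\nm{T_0}$.
\item[\rm (iii)] $\mathcal{H}^\alpha$-almost every point of $Q_0$ is interior to a cube $Q_k$ of each generation $k$, with
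$r_{Q_k}\nm{T_{Q_k}}\to\infty$ as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=(\alpha+d-1)/2$, and choose $\theta$ such that $C_\beta\,\theta^{\alpha-\beta}\leq 1/4$. By Lemma~\ref{lemma:cell}(iv), the sum in (i) is at most
$(\theta^kr_0)^{\alpha-\beta}C_\beta^kr_0^\beta\leq 4^{-k}r_0^\alpha$.

By Lemma~\ref{lemma:cell}(iii), at least $(k-1)/2$ of the $k$ proper ancestors of a cell of generation $k$ are good. Hence
$\nm{T_Q}\geq\Lambda^{(k-1)/2}\nm{T_0}$, which gives (ii).

By (i), the points lying in infinitely many small cubes form an $\mathcal{H}^\alpha$-null set. The same is true of the countably many hyperplanes
which contain the boundaries of the cubes and of their sectors $\Sigma_u$. All remaining points of $Q_0$ satisfy (iii), in view of (ii).
\end{proof}

Fix a sense-preserving M\"obius transformation $\iota$ such that
\begin{equation*}
  |\iota(y)|=|y+e|^{-1}, \quad \nm{D\iota(y)}=|y+e|^{-2},
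\end{equation*}
namely $(y+e)/|y+e|^2$ followed by a linear reflection. It maps $\HH$ into $\B\setminus\{0\}$.
Below, $\lesssim$ indicates an inequality up to a factor which is independent of the point considered.

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Apply Lemma~\ref{lemma:small} with $\alpha=d$, and take as the root
\begin{equation} \label{eq:root}
  Q_0=[-1,1]^d, \quad A_0(z)=z+2e.
\end{equation}
Let $\F$ consist of the cells which are not small and have no small ancestor. Each generation of $\F$ is finite, so the union $E_k$ of its cubes
of generation $k$ is compact. Put $E_*=\bigcap_kE_k$. Apart from a null set, $Q_0\setminus E_*$ is covered by small cubes. Thus the Lebesgue measure of $E_*$ satisfies
\begin{equation*}
  |E_*|\geq 2^d\bigg(1-\sum_{k=1}^\infty 4^{-k}\bigg)>0.
\end{equation*}
By Lemma~\ref{lemma:tree}, the mapping $g$ of this tree takes $\HH$ into $\HH$. Hence
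$F=\iota\circ g\colon\HH\to\B\setminus\{0\}$ is locally injective and $K$-quasiregular.

Let $z$ and $Q$ be as in \eqref{eq:tree}, and let $k$ be the generation of $Q$. Since $r_Q\geq\theta^k$, Lemma~\ref{lemma:small}(ii) gives
\begin{equation} \label{eq:F}
  |F(z)|\leq\Lambda^{1/2}\theta^{km}, \quad
  \nm{DF(z)}\leq\frac{63\Lambda\nm{T_Q}}{r_Q^2\nm{T_Q}^2}\leq 63\Lambda^{3/2}\theta^{k(m-1)}.
\end{equation}
Outside $P^*_{Q_0}$ we have $\nm{Dg}\leq 3$, and outside $P_{Q_0}$ we have $g=A_0$. Therefore
\begin{equation} \label{eq:DF}
  \nm{DF(z)}\lesssim(1+|z|)^{-2} \quad\text{for almost every } z\in\HH.
\end{equation}

Suppose next that $|z-(x,0)|\leq\theta^{j+1}$ for some $x\in E_*$ and $j\geq 0$. The point $x$ lies in a cube $Q'\in\F$ of generation $j+1$.
If $\widehat{Q}$ is its parent, then Lemma~\ref{lemma:cell}(i) yields $\sigma_{\widehat{Q}}(z)\leq-14\theta^{j+1}+3\theta^{j+1}<0$.
Hence $z\in P^*_{\widehat{Q}}$, and \eqref{eq:F} holds with some $k\geq j$. As $|F|<1$, we conclude that
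\begin{equation} \label{eq:flat}
  |F(z)|\lesssim\dist(z,E_*)^m, \quad z\in\HH.
\end{equation}

Let $x_0$ be a density point of $E_*$, and let $\Psi$ be a sense-preserving M\"obius transformation of $\B$ onto $\HH$ with $\Psi(0)=(x_0,\tau)$.
It carries the normalized surface measure to the probability measure whose density is proportional to $\tau^d(\tau^2+|x-x_0|^2)^{-d}$.
Hence $E=\Psi^{-1}(E_*)$ has measure greater than $1-\varepsilon$ if $\tau$ is small. Put $f=F\circ\Psi$.
Since $\nm{D\Psi}\lesssim(1+|\Psi|)^2$, the derivative of $f$ is bounded by \eqref{eq:DF}, and $f$ is Lipschitz.
Since $\Psi$ is smooth near $E$ and $f$ is bounded, \eqref{eq:flat} implies $|f(y)|\lesssim\dist(y,E)^m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ae}}

It is enough to control limits along vertical lines, by the following known fact; compare \cite{MR:1972}.

\begin{lemma} \label{lemma:angular}
Let $F$ be bounded and quasiregular in $\HH$. If $F(x,t)\to a$ as $t\to 0^+$, then $F$ has angular limit $a$ at $x$.
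\end{lemma}

\begin{proof}
A uniformly bounded family of $K$-quasiregular mappings is normal, its limits are quasiregular, and a non-constant quasiregular mapping
has discrete fibers \cite{R:1993}. Every limit of the mappings $z\mapsto F((x,0)+\lambda z)$, as $\lambda\to 0^+$, equals $a$ on the vertical axis
and is therefore constant. Thus these mappings tend to $a$ locally uniformly in $\HH$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
Apply Lemma~\ref{lemma:small} with the given $\alpha$ and $m=1$. Take the root \eqref{eq:root}, and let $\F$ consist of all its descendants.
The resulting mapping $g$ takes $\HH$ into $\HH$. Let $x$ and $Q_k$ be as in Lemma~\ref{lemma:small}(iii).
For each $k$, we have $(x,t)\in P^*_{Q_k}$ when $t$ is small enough. The cell in \eqref{eq:tree} for $z=(x,t)$ is then $Q_j$ for some $j\geq k$.
It follows that $g(x,t)\cdot e\to\infty$ as $t\to 0^+$.

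Carry out the same modification of $A_0$ over each cube $Q_0+2v$, $v\in\Z^d$. The pyramids over these cubes are pairwise disjoint and locally finite in $\HH$.
We obtain a locally injective $K$-quasiregular mapping $g\colon\HH\to\HH$ such that $\iota\circ g$ has vertical limit zero at
$\mathcal{H}^\alpha$-almost every point of $\R^d$. Lemma~\ref{lemma:angular} and a M\"obius transformation of $\B$ onto $\HH$ complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:lusin}}

After a M\"obius change of coordinates in the target, the construction of Section~\ref{sec:constr} sends most of a cube close to any prescribed point.
We repeat this step with more and more accurate targets.

Fix $\Lambda$ by Lemma~\ref{lemma:small} with $\alpha=d$ and $m=1$, so that $K$ depends only on $n$. Let $\varrho$ be the hyperbolic
distance in $\B$, with density $2/(1-|y|^2)$. It dominates the Euclidean distance. A point $x\in\R^d$ is \emph{regular} for $F\colon\HH\to\B$ if $F$ extends smoothly
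to a neighborhood of $(x,0)$ in $\R^n$, with $F(x,0)\in\B$ and $DF(x,0)$ admissible. We call $F$ \emph{tame} if it is locally injective and
$K$-quasiregular, and almost every point of $\R^d$ is regular.

\begin{lemma} \label{lemma:step}
Let $F$ be tame, let $\psi\colon\R^d\to\B$ be measurable, let $W\subset\R^d$ be bounded and open, and let $\varepsilon>0$.
Then there are a tame mapping $\widetilde{F}$, equal to $F$ for $t\geq\varepsilon$, and a set $X$ with $|X|<\varepsilon$,
such that every $x\in W\setminus X$ is regular for both mappings and
\begin{enumerate}
\item[\rm (i)] $\varrho\big(\widetilde{F}(x,0),\psi(x)\big)\leq\varepsilon$;
\item[\rm (ii)] $\varrho\big(\widetilde{F}(x,t),F(x,0)\big)\leq\varrho\big(F(x,0),\psi(x)\big)+\varepsilon$ whenever $\widetilde{F}(x,t)\neq F(x,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\delta<\min\{1,\varepsilon/4\}$, and let $x_0\in W$ be a regular point at which $\psi$ is approximately continuous. Put $a=F(x_0,0)$, and choose $b\neq a$ with
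$\varrho(b,\psi(x_0))<\delta$. The set $D=\{y:\varrho(y,a)<\varrho(b,a)\}$ is a Euclidean ball with closure in $\B$.
Let $\Theta$ be a sense-preserving M\"obius transformation of $D$ onto $\HH$ with $\Theta(b)=\infty$. The mapping $h=\Theta\circ F$ is smooth near $(x_0,0)$.
Its first order Taylor polynomial $A$ at this point has admissible linear part, and $A(x_0,0)\in\HH$.

Let $Q$ be a cube with center $x_0$ and side length $2r$, oriented according to (C1). Let $Q^+$ be its concentric dilate by the factor $1+\delta$, and let
$R=Q^+\times[-2r,2r]$. Take a smooth function $0\leq\chi\leq 1$, supported in the interior of $R$ and equal to one near $Q\times[-r,r]$,
with $|\nabla\chi|\leq C(n)/(\delta r)$. Put $\widetilde{h}=h+\chi\,(A-h)$. On $R$ we have $A-h=O(r^2)$ and $DA-Dh=O(r)$, so that
$D\widetilde{h}-DA\to 0$ uniformly on $R$ as $r\to 0^+$. For all sufficiently small $r$, therefore:
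\begin{itemize}
\item $Q^+\subset W$, $2r<\varepsilon$, and $(Q,A)$ is a cell;
\item $\widetilde{h}$ maps $R$ into $\HH$ and has admissible derivative throughout $R$;
\item all $x\in Q^+$ are regular for $F$ and satisfy $\varrho(F(x,0),a)<\delta$;
\item $\varrho(\psi(x),b)<2\delta$ on $Q^+$, outside a set of measure at most $\delta|Q^+|$.
\end{itemize}

Choose $M$ so large that $\varrho(\Theta^{-1}(y),b)<\delta$ whenever $y\cdot e\geq M$, and take $(Q,A)$ as the root.
By Lemma~\ref{lemma:small}(iii), some generation contains finitely many cells $Q'$ with $r_{Q'}\nm{T_{Q'}}\geq M$ whose union $Y$ has measure greater than $(1-\delta)|Q|$.
These cells and their ancestors form a finite tree. Let $g$ be its mapping, and define
\begin{equation*}
  \widetilde{F}=\Theta^{-1}\circ g \ \text{ on } \HH\cap P_Q, \qquad
  \widetilde{F}=\Theta^{-1}\circ\widetilde{h} \ \text{ on } (\HH\cap R)\setminus P_Q,
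\end{equation*}
and $\widetilde{F}=F$ elsewhere. We have $g=A$ outside $P_Q$, $\widetilde{h}=A$ near $P_Q$, and $\widetilde{h}=h$ near $\partial R$, so the definitions
agree on open overlaps. By Lemma~\ref{lemma:tree}, $\widetilde{F}$ is locally injective and $K$-quasiregular, and it maps $\HH\cap R$ into $D$.
Since the tree is finite, near almost every point of $Q$ the mapping $g$ coincides with one of the admissible affine maps $A_u$, and its
boundary value lies in $\HH$ by Lemma~\ref{lemma:cell}(ii). Thus $\widetilde{F}$ is tame.

For almost every $x\in Y$ we have $g(x,0)\cdot e\geq M$. If in addition $\varrho(\psi(x),b)<2\delta$, then $\varrho(\widetilde{F}(x,0),\psi(x))\leq 3\delta$ and
\begin{equation*}
  \varrho\big(\widetilde{F}(x,t),F(x,0)\big)\leq\varrho(a,b)+\delta\leq\varrho\big(F(x,0),\psi(x)\big)+4\delta, \quad 0<t\leq 2r.
\end{equation*}
Hence (i) and (ii) hold on a subset of $Q^+$ of relative measure at least $(1-\delta)(1+\delta)^{-d}-\delta$.

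The cubes $Q^+$ obtained in this way form a Vitali cover of almost all of $W$. Choose finitely many pairwise disjoint ones which cover $W$
up to measure $\delta$, and modify $F$ over each of them as above. The lemma follows if $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lusin}]
By a M\"obius transformation, we may replace the domain $\B$ by $\HH$ and regard $\varphi$ as defined on $\R^d$. Put $\varphi_k=(1-1/k)\varphi$.
Then $\varphi_k\to\varphi$ and $\varrho(\varphi_{k-1},\varphi_k)\to 0$ pointwise.

Let $F_0$ be a sense-preserving M\"obius transformation of $\HH$ onto $\frac12\B$; it is tame. For $k\geq 1$, obtain $F_k$ from $F_{k-1}$ by Lemma~\ref{lemma:step} with
$\psi=\varphi_k$, $W=(-k,k)^d$ and $\varepsilon=2^{-k}$. On each compact subset of $\HH$ this sequence is eventually constant. Its limit
$F\colon\HH\to\B$ is therefore locally injective and $K$-quasiregular.

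By the Borel--Cantelli lemma, almost every $x$ satisfies the conclusions of Lemma~\ref{lemma:step} for all large $k$. Fix such a point.
By (i), we have $F_k(x,0)\to\varphi(x)$ and $\varrho(F_{k-1}(x,0),\varphi_k(x))\to 0$. Given $\eta>0$, (ii) now provides a large $k$ such that
$|F_k(x,0)-\varphi(x)|<\eta$ and
\begin{equation*}
  |F_j(x,t)-\varphi(x)|<\eta \quad\text{whenever } j>k \text{ and } F_j(x,t)\neq F_{j-1}(x,t).
\end{equation*}
For each $t>0$, the value $F(x,t)$ is either $F_k(x,t)$ or one of these values $F_j(x,t)$. Since $x$ is regular for $F_k$, it follows that
$|F(x,t)-\varphi(x)|<\eta$ for all small $t$. Thus $F$ has vertical limit $\varphi(x)$ at $x$, and this is an angular limit by Lemma~\ref{lemma:angular}.
\end{proof}

\end{document}
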